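\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cB}{\mathcal B}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\not\leftrightarrow}
\newcommand{\Aut}{\operatorname{Aut}}

\title{Locality and Continuity of Bernoulli Site Percolation\\
on Quasi-Transitive Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

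\begin{abstract}
We show that the percolation probability of Bernoulli site percolation is
jointly continuous in the parameter and the graph, among quasi-transitive
graphs with a bounded number of orbits and critical probability below one.
Along a locally convergent sequence of such graphs, the critical
probabilities converge and the percolation probabilities converge uniformly
on $[0,1]$. In particular, there is no infinite cluster at criticality,
which is the site form of a conjecture of Benjamini and Schramm. The main
new ingredients are a finite-size criterion that uses only isoperimetry and
a bisection inequality for pairs of distinct site clusters.
\end{abstract}

\begingroup\footnotesize\tableofcontents\endgroup

\section{Introduction and main result}

Let $G=(V,E)$ be an infinite, connected, locally finite graph with a root
$o$. Under $\PP_p$ each vertex is open with probability $p$, independently
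of the others. Write $K_x$ for the open cluster of $x$, which is empty if
$x$ is closed, and put
\[
 \theta_G(p)=\PP_p(|K_o|=\infty),\qquad
 p_c(G)=\inf\{p:\theta_G(p)>0\}.
\]
By the orbits of $G$ we mean the orbits of $\Aut(G)$ on $V$. The graph is
quasi-transitive if there are finitely many.

\begin{theorem}[Locality of the percolation probability]\label{thm:main}
Let $k\geq1$, and let $(G_n)$ be rooted graphs, each with at most $k$
orbits and with $p_c(G_n)<1$. If $G_n\to G$ locally, then $\theta_G$ is
continuous on $[0,1]$, and
\[
 p_c(G_n)\longrightarrow p_c(G)<1,\qquad
 \sup_{0\leq p\leq1}|\theta_{G_n}(p)-\theta_G(p)|\longrightarrow0.
\]
\end{theorem}

Local convergence means that, for each radius, the balls about the roots
are eventually isomorphic as rooted graphs. Neither hypothesis can be
dropped. The cylinders $\Z\times(\Z/n\Z)$ have $p_c=1$ and converge to
$\Z^2$. For the orbit bound, replace the vertices of $\Z^2$ by $n\times n$
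boxes and its edges by paths of length $n$. Rooted at the center of a box,
these graphs converge to $\Z^2$, while their critical probabilities tend to
one from below.

The continuity assertion contains the following statement, which we prove
separately.

\begin{theorem}[No site percolation at criticality]\label{thm:critical}
If $G$ is quasi-transitive and $p_c(G)<1$, then $\theta_G(p_c(G))=0$.
\end{theorem}

\begin{corollary}[Uniform critical decay]\label{cor:uniform}
Fix $k$ and $\Delta$. As $m\to\infty$, $\PP_{p_c(G)}(|K_o|\geq m)\to0$
uniformly over rooted graphs with at most $k$ orbits, degrees at most
$\Delta$, and $p_c(G)<1$.
\end{corollary}

These results are qualitative: we obtain no rate in Theorem~\ref{thm:main}
or Corollary~\ref{cor:uniform}. Applied to line graphs,
Theorem~\ref{thm:main} also gives locality of the bond critical probability
for quasi-transitive graphs.

\textbf{Graph convention.} Unless stated otherwise, graphs are infinite,
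connected and locally finite, and $\Delta$ bounds the degrees. We write
$B_r(x)$ for a ball, $N(v)$ for the set of neighbors of $v$, and
$\partial S$ for the outer vertex boundary of $S$. If $S$ is finite and
connected, $K[S]$ is the cluster containing $S$ after all sites of $S$ have
been declared open.

\textbf{Selection convention.} Unspecified choices, including the order of
an exploration, are made according to a fixed enumeration of $V$.

Section~\ref{sec:prelim} lists the quoted results and proves a uniform
isoperimetric inequality and lower semicontinuity of $p_c$.
Section~\ref{sec:twoarm} contains a two-arm bound.
Sections~\ref{sec:super}, \ref{sec:nonuni} and~\ref{sec:poly} prove
Theorem~\ref{thm:critical} for unimodular graphs of superpolynomial growth,
for nonunimodular graphs, and for graphs of polynomial growth.
Section~\ref{sec:multi} proves a finite-size criterion that requires no
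symmetry. Section~\ref{sec:proof} assembles the proof.

Easo and Hutchcroft \cite{EH} proved locality of $p_c$ for bond percolation
on transitive graphs, and sketched continuity of $\theta$ in the
supercritical phase. Tran and Nguyen \cite{TN} proved locality of $p_c$ for
site percolation on transitive graphs. Their theorem is the first limit in
Theorem~\ref{thm:main} for $k=1$; we do not use it. Absence of percolation
at criticality was conjectured in \cite{BS}. It was proved for bonds under
exponential growth in \cite{Hut16}, and recently for bonds on all
quasi-transitive graphs with $p_c<1$ in \cite{OAI2}. For sites on $\Z^d$ it
was obtained in \cite{BL,OAI1} from the inequality conjectured by Kozma and
Nitzan \cite{KN}.

Our proof of Theorem~\ref{thm:critical} owes its plan to \cite{OAI2}. From
there come the division by growth, the bisection of a path between two
large clusters, the use of martingale increments to select a connection,
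and the outline of Section~\ref{sec:poly}. Bisection meets an obstacle for
sites that is absent for bonds: opening one site can join three clusters.
Lemmas~\ref{lem:reserve} and~\ref{lem:double} are the new tools that
overcome it, and they also replace the entropy estimates of \cite{OAI2}.
Section~\ref{sec:multi} adapts the exploration from midway seeds introduced
by Diskin, Easo, Ramanan Radhakrishnan, Sudakov and Tassion \cite{DERST}.
Our changes are to run it from a finite-size hypothesis and to let it
recover from failed rounds.

\section{Preliminaries and lower semicontinuity}\label{sec:prelim}

\subsection{Quoted results}

We use the Harris and BK inequalities freely. The former gives the
square-root trick: if a union of $N$ increasing events has probability at
least $1-\delta$, then one of them has probability at least
$1-\delta^{1/N}$. In (Q1)--(Q3), $G$ is quasi-transitive, with orbit
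representatives $o_1,\dots,o_k$.

\medskip\noindent\textbf{(Q1) Sharpness} \cite{AV}. If $p<p_c$, then
$\EE_p|K_x|<\infty$ for all $x$.

\medskip\noindent\textbf{(Q2) Mass transport} \cite{BLPS},
\cite[Section~8.2]{LP}. There are weights $\mu(x)>0$ with
$\mu(x)/\mu(y)=|\mathrm{Stab}_x\,y|/|\mathrm{Stab}_y\,x|$, and every
diagonally invariant $F\geq0$ satisfies
\begin{equation}\label{eq:mtp}
 \sum_i\sum_yF(o_i,y)=\sum_i\sum_yF(y,o_i)\frac{\mu(y)}{\mu(o_i)}.
\end{equation}
The graph is unimodular if $\mu$ is constant on orbits. In that case, a
random root $\rho$ equal to $o_i$ with probability proportional to
$1/\mu(o_i)$ satisfies $\EE\sum_yF(\rho,y)=\EE\sum_yF(y,\rho)$.

\medskip\noindent\textbf{(Q3) Growth} \cite{Gro,Tro85,Los,Tro03}. Either
$\log|B_r(o)|/\log r\to\infty$, or $|B_r(o)|=O(r^d)$ for some integer $d$.
In the second case $\Aut(G)$ has a compact open normal subgroup whose
quotient is finitely generated, virtually nilpotent and quasi-isometric
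to $G$.

\medskip\noindent\textbf{(Q4) The Kozma--Nitzan inequality.} Let the sites
of a graph be open independently, with arbitrary probabilities in $[0,1]$.
If $x\notin A\cup T$, then
\begin{equation}\label{eq:kn}
 \PP(x\lr A,\ x\lr T)\geq\PP(x\lr A)\inf_{a\in A}\PP(a\lr T).
\end{equation}
This is proved for independent hyperedges on a finite vertex set in
\cite{BL,OAI1}; see \cite{Gou,Jor} for expositions. To pass to sites, take
the vertex set $V\sqcup E$ and represent a site by the hyperedge consisting
of that site and its incident edges. Infinite graphs follow by exhaustion,
first for finite $A$ and then for all $A$.

\medskip
We also use the standard \emph{modification principle}. Let
$p_0\leq p\leq1-p_0$. Suppose that each configuration $\omega$ is assigned
$M(\omega)$ modifications, each changing at most $j$ sites and producing a
configuration in an event $\mathcal E$. If no configuration is produced
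more than $L$ times, then
\begin{equation}\label{eq:mod}
 \EE_pM\leq L\,p_0^{-j}\,\PP_p(\mathcal E).
\end{equation}
The modifications may depend on independent auxiliary variables, which are
held fixed.

\subsection{Uniform isoperimetry}

\begin{lemma}[Isoperimetry]\label{lem:iso}
There is $c=c(k,\Delta)>0$ with the following property. If $G$ has at most
$k$ orbits and $p_c(G)<1$, then $|\partial S|\geq c|S|^{1/5}$ for every
finite $S\subset V$.
\end{lemma}

\begin{proof}
Fix an orbit $O$. Every vertex is within distance $k-1$ of $O$. Joining
points of $O$ at distance at most $2k$ therefore gives a connected
transitive graph $H$, whose degree $\Delta_H$ is bounded in terms of $k$
and $\Delta$. Let $v(r)$ be the volume of its $r$-balls, and let $\gamma$
be a bi-infinite geodesic in $H$.

The distance to $\gamma$ is unbounded. Otherwise $G$ would have linear
growth, hence infinitely many spheres of bounded size, hence $p_c=1$. Take
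$x$ at distance $2r+1$ from $\gamma$, with nearest point $\gamma(0)$. The
$r$-balls about $x$, $\gamma(0)$ and $\gamma(\pm(2r+1))$ are disjoint, so
$v(3r+1)\geq4v(r)$. Since $\log4/\log3>5/4$, we get $v(r)\geq cr^{5/4}$.

If $H$ is unimodular, \cite[Lemma~10.46]{LP} gives
$|\partial_HS|\geq c|S|/r$ whenever $v(r)\geq2|S|$. Hence
$|\partial_HS|\geq c|S|^{1/5}$. If $H$ is nonunimodular, its weights
satisfy $\sum_{y\sim x}\mu(y)/\mu(x)=\Delta_H$ by \eqref{eq:mtp}. These
ratios are fractions with numerator and denominator at most $\Delta_H$, and
they are not all equal to one. Thus
$\sum_{y\sim x}\sqrt{\mu(y)/\mu(x)}\leq(1-c)\Delta_H$. By the Schur test
the adjacency operator has norm at most $(1-c)\Delta_H$, which gives
$|\partial_HS|\geq c|S|$.

Finally, for finite $S\subset V$ put $S'=\{x\in O:d(x,S)\leq k\}$. Then
$|S'|\geq c|S|$, and every point of $\partial_HS'$ is within distance $3k$
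of $\partial S$.
\end{proof}

\subsection{Lower semicontinuity}

Let $G_n\to G$ be as in Theorem~\ref{thm:main}. Every orbit of $G_n$ meets
the $k$-ball about the root. Hence, for each $r$ and all large $n$,
\begin{equation}\label{eq:balls}
 \text{every $r$-ball of $G_n$ is isomorphic, as a rooted graph, to an
 $r$-ball of $G$.}
\end{equation}
The limit has at most $k$ orbits, because $k+1$ inequivalent vertices would
be distinguished by balls of some finite radius. In particular the degrees
are uniformly bounded. The inequality of Lemma~\ref{lem:iso} concerns
finite sets, so it passes to $G$.

\begin{lemma}[Lower semicontinuity]\label{lem:lsc}
We have $p_c(G)\leq\liminf_np_c(G_n)$.
\end{lemma}

\begin{proof}
The argument is standard; compare \cite[Section~2]{TN}. Let $p<p_c(G)$. By
(Q1) there are $r$ and $\lambda<1$ such that, for every $z$,
\[
 \Delta\sum_{v:\,d(z,v)=r}\PP_p(z\lr v\text{ in }B_r(z))\leq\lambda.
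\]
By \eqref{eq:balls} this also holds in $G_n$ for large $n$. Cut an open ray
into consecutive disjoint pieces, each ending when it first reaches
distance $r$ from its initial vertex. By the BK inequality, $j$ such pieces
exist with probability at most $\lambda^j$. Hence $\theta_{G_n}(p)=0$.
\end{proof}

\section{Site two-arm inequality}\label{sec:twoarm}

In this section and the next, $G$ is unimodular and quasi-transitive with
$p_c<1$, and $p\in[p_c/2,p_c)$. All clusters are then finite. We put
$q=1-p$. The constants $c,C$ depend only on $G$. The following bound goes
back to \cite{AKN,Hut20}, and the transitive site case is in
\cite[Section~3]{TN}.

\begin{lemma}[Two arms]\label{lem:twoarm}
For every $v$ and $s\geq1$, the probability that $v$ is closed and adjacent
to two distinct clusters of size at least $s$ is at most $Cs^{-1/2}$.
Consequently there is almost surely at most one infinite cluster at $p_c$.
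\end{lemma}

\begin{proof}
Put $g(K)=\min\{1,|K|/s\}$ and let $\rho$ be the random root of (Q2). Let
$g^-$ be the sum of $g$ over the clusters adjacent to $\rho$ when $\rho$ is
forced closed, and let $g^+$ be the value of $g(K_\rho)$ when $\rho$ is
forced open. Then $g^--g^+\geq-1/s$ always, and $g^--g^+\geq1$ when two of
the adjacent clusters have size at least $s$. By mass transport,
\[
 q\,\EE g^-=\EE\Bigl[g(K_\rho)\frac{|\partial K_\rho|}{|K_\rho|}\Bigr],
 \qquad p\,\EE g^+=\EE g(K_\rho),
\]
where a closed root contributes zero. With
$H=p|\partial K_\rho|-q|K_\rho|$ this gives
\[
 pq\,\EE(g^--g^+)\leq\EE\bigl[|H|/\max\{s,|K_\rho|\}\bigr].
\]
Explore $K_\rho$ one site at a time. When $\rho$ is open, $H$ is the final
value of a martingale with increments bounded by one, reached after at most
$(\Delta+1)|K_\rho|$ steps. Doob's inequality gives
$\EE[|H|;|K_\rho|\leq2^js]\leq C(2^js)^{1/2}$. Summing over dyadic ranges
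proves the bound at $\rho$, and hence at every vertex.

Suppose that there are two infinite clusters at $p_c$ with positive
probability. Opening the sites of a path one by one shows that some $v$ is
closed and adjacent to two infinite clusters with positive probability. Let
$p\uparrow p_c$ in the monotone coupling and then let $s\to\infty$. This
contradicts the bound.
\end{proof}

\section{Site bisection and superpolynomial growth}\label{sec:super}

Fix a large integer $s$. Let $\cG$ be an independent set of \emph{ghosts},
containing each vertex with probability $1/s$, and define
\[
 \cD(x,y)=\{x\lr\cG,\ y\lr\cG,\ x\nlr y\}.
\]
We show that a third vertex can be attached to one of the two clusters at
bounded cost.

\subsection{An exploration with reserved sites}

Fix a vertex $z$ and a finite set $D$. Let $h(D)$ be the probability of the
event $\mathcal E$ that the cluster of $z$ in $G\setminus D$ has at least
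$s$ vertices.

The following exploration examines $z$ first, and afterwards unexamined
neighbors of accepted sites. It never examines a site of $D$. Before each
step, let $h$ be the $\PP_p$-probability of $\mathcal E$ given that the
accepted sites are open and all other examined sites are closed. Let $h_1$
and $h_0$ be its values when the next site $v$ is in addition open or
closed, and put $d=h_1-h_0\in[0,1]$. Using an auxiliary uniform variable,
\emph{reserve} $v$ with probability $qd/3$. A reserved site is neither read
nor accepted. An unreserved site is read, and is accepted if it is open.
The exploration \emph{succeeds}, and stops, when $s$ sites have been
accepted. It also stops when nothing remains to be examined.

\begin{lemma}[Reserved sites]\label{lem:reserve}
Suppose that the sites of a fixed set $B$ are closed, and that the others
are open independently with probability $p$. With probability at least
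$qh(D)/11$, the exploration succeeds or reserves a site of $B$.
\end{lemma}

\begin{proof}
Stop also at the first reserved site of $B$, and let $I$ indicate that this
has happened. We claim that $h+h^2+9I/q$ is a submartingale.

At a site outside $B$, reading the site would increase $h+h^2$ by $pqd^2$
on average. Reservation moves probability $pqd/3$ from the outcome $h_1$ to
the outcome $h_0$, and the two values of $h+h^2$ differ by at most $3d$.
The mean increment is therefore nonnegative. At a site of $B$, the quantity
$h+h^2$ falls by at most $3d$, while $9I/q$ rises by $3d$ on average.

The initial value is at least $h(D)$. The final value is at most $11/q$,
and it is zero outside the event in the statement.
\end{proof}

\subsection{Sites that cut both connections}

Say that a set \emph{cuts} $x$ if it meets every open path from $x$ to
$\cG$. The \emph{backbone} $\cB_x$ is the union of the self-avoiding open
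paths from $x$ to $\cG$. On $\cD(x,y)$ define
\begin{equation}\label{eq:D}
 D=\{v:\ N(v)\text{ cuts both $x$ and $y$}\}.
\end{equation}
This set is determined by $\cG$, $\cB_x$ and $\cB_y$. Its sites are
adjacent to both $K_x$ and $K_y$, so they are closed.

\begin{lemma}[Doubly cutting sites]\label{lem:double}
For all $x,y$ and $j\geq1$, we have
$\PP(\cD(x,y),\,|D|\geq Cj)\leq2^{-j}$.
\end{lemma}

\begin{proof}
Since $\binom Mj\geq(M/j)^j$, it suffices to prove that
$\EE[\binom{|D|}j;\cD(x,y)]\leq C^j$. Take $J\subset D$ with $|J|=j$. Close
open neighbors of $J$ one at a time, for as long as this can be done while
keeping $x\lr\cG$ and $y\lr\cG$. Let $U$ be the set of neighbors of $J$
that remain open. Each site of $U$ is now pivotal for one of the two
connections. By \eqref{eq:D}, each $v\in J$ has a neighbor $u$ pivotal for
$x\lr\cG$ and a neighbor $u'$ pivotal for $y\lr\cG$. Now open $J$.

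Call a vertex a \emph{center} if, in the resulting configuration, it has
open paths to $x$, to $y$ and to $\cG$ that are otherwise disjoint. Paths
of length zero are allowed. The site $u$ above is a center: split a
self-avoiding path from $x$ to $\cG$ at $u$, and reach $y$ through $v$ and
$u'$. Thus each site of $J$ is adjacent to a center.

Conversely, every center lies in $U\cup J$. Suppose that a center $w$ does
not. Before $J$ was opened, $w$ belonged to the cluster of $x$, say. Let
$u_1,\dots,u_r$ be the sites of $U$ in that cluster, in their order along a
path from $x$ to $\cG$. Let $W$ be the component of $w$ after these sites
are removed. Each of the three paths from $w$ either ends in $W$, at $x$ or
at a ghost, or leaves $W$ through some $u_i$. Hence $W$ touches three
different terms of the list $x,u_1,\dots,u_r,\cG$. The first and last of
these give a path from $x$ to $\cG$ avoiding the middle one, contrary to
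its pivotality.

There are therefore at most $(\Delta+1)j$ centers. So the final
configuration determines $J$, and then the original configuration, up to
$C^j$ possibilities. At most $(\Delta+1)j$ sites were changed, and
\eqref{eq:mod} finishes the proof.
\end{proof}

\subsection{Bisection}

\begin{proposition}[Site bisection]\label{prop:bisect}
There are $\alpha,c>0$, depending only on $G$, such that the following
holds for every $\vartheta>0$ and all $s\geq s_0(G,\vartheta)$. Suppose
that $\PP_p(|K_z|\geq2s)\geq\vartheta$ for all $z$, and that
$\PP(\cD(x,y))\geq s^{-\alpha}$. Then, for every $z$,
\[
 \PP(\cD(x,z))+\PP(\cD(z,y))\geq c\vartheta\,\PP(\cD(x,y)).
\]
\end{proposition}

\begin{proof}
Write $\cD=\cD(x,y)$ and $m=\lceil s^{1/8}\rceil$.

\textbf{Step 1: deleting $D$ costs little.} For a deterministic set $D$,
let $\psi(D)$ be the probability that the ordinary exploration of $K_z$,
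stopped once it finds $m$ open sites, examines a site of $D$. We claim
that, if $|D|\leq\log s$,
\begin{equation}\label{eq:hD}
 h(D)\geq\vartheta-\psi(D)-C^{|D|}m^{-1/2}.
\end{equation}
Suppose that $|K_z|\geq2s$, that this exploration avoids $D$, and that
$\mathcal E$ fails. The component of $z$ in $K_z\setminus D$ then has size
in $[m,s)$. There are at most $\Delta|D|$ components, so another one also
has size at least $m$. Close $D$, and reopen its originally open sites one
at a time. Just before these two components merge, a closed site of $D$ is
adjacent to two distinct clusters of size at least $m$. Now \eqref{eq:mod}
and Lemma~\ref{lem:twoarm} give \eqref{eq:hD}.

From now on $D$ is the random set \eqref{eq:D}. A cluster with fewer than
$\sqrt s$ vertices contains a ghost with probability at most $s^{-1/2}$.
Lemma~\ref{lem:twoarm} therefore gives $\PP(\cD,\,v\in D)\leq Cs^{-1/4}$
for each $v$. The exploration defining $\psi$ uses an independent
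configuration and examines at most $Cm$ sites, so
$\EE[\psi(D);\cD]\leq Cs^{-1/8}$. By Lemma~\ref{lem:double},
$|D|\leq C\alpha\log s$ on $\cD$, outside an event of probability
$s^{-2\alpha}$. Choose $\alpha<1/8$ so small that this bound implies
$|D|\leq\log s$ and $C^{|D|}\leq m^{1/4}$. For large $s$ we obtain
\begin{equation}\label{eq:meanh}
 \EE[h(D);\cD]\geq\tfrac12\vartheta\,\PP(\cD).
\end{equation}

\textbf{Step 2: finding a reserved contact.} On $\cD$, condition on $K_x$,
$K_y$ and their ghosts. This determines $D$. The sites of
$B=\partial K_x\cup\partial K_y$ are closed, and the variables outside
$K_x\cup K_y\cup B$ retain their product law. If $z\in K_x\cup K_y$, then
$z\lr\cG$. Otherwise run the exploration with reserved sites from $z$. It
cannot cross $B$, so Lemma~\ref{lem:reserve} applies. On success, $K_z$
contains a ghost with conditional probability at least $1/2$. By
\eqref{eq:meanh},
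\[
 c\vartheta\,\PP(\cD)\leq\PP(\cD,\,z\lr\cG)+\PP(\mathcal R),
\]
where $\mathcal R$ is the event that $\cD$ holds, $z\nlr\cG$, and some
$v\in B$ is reserved. The first event on the right is contained in
$\cD(x,z)\cup\cD(z,y)$. It remains to bound $\PP(\mathcal R)$ by a constant
times the probability of this union.

\textbf{Step 3: attaching $z$.} Hold $\cG$ and the auxiliary variables
fixed. On $\mathcal R$, the site $v$ is not in $D$, and it is either $z$ or
adjacent to $K_z$. After exchanging $x$ and $y$ if necessary, $N(v)$ does
not cut $y$ and one of the following holds:
\begin{itemize}
\item[(a)] $v$ is adjacent to $\cB_x$;
\item[(b)] $v$ is adjacent to $K_x$ and to neither backbone.
\end{itemize}
Indeed, if $N(v)$ cuts one of the two vertices, then $v$ is adjacent to
its backbone and $N(v)$ does not cut the other.

Open $v$ and close its neighbors outside $K_z\cup\cB_x$. In case (b), make
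one exception: keep a neighbor $u\in K_x$ that is joined to $x$ by an open
path containing no other neighbor of $v$. In the new configuration
$\omega'$, the event $\cD$ still holds and $z\lr x$. So
$\omega'\in\cD(z,y)$.

We show that $\omega'$ leaves boundedly many possibilities for $v$. The old
cluster $K_z$ has no ghost and is attached only through $v$, so it is
disjoint from the new backbone of $x$. Suppose that (a) holds or that
$v\in\cG$. On any self-avoiding open path from $z$ to $x$, the first vertex
of the new backbone is then $v$ or a neighbor of $v$. This leaves at most
$\Delta+1$ possibilities.

In the remaining case, $K_z\cup\{v\}$ has no ghost and is attached only
through $u$, and no backbone site was closed. Both backbones are therefore
unchanged, and so is $D$. The exploration read none of the changed sites:
$v$ was reserved, and the others were open sites outside $K_z$. It thus
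runs identically in $\omega'$. The reserved site $v$ lies on every open
path from $z$ to $x$, and no other reserved site does. Indeed, if $z$ is
reserved, it is the only reserved site. Otherwise, of two reserved sites on
a self-avoiding open path, the later one can be reached directly through
the accepted sites, bypassing the earlier one. So $v$ is determined.

At most $\Delta+1$ sites were changed, and \eqref{eq:mod} gives
$\PP(\mathcal R)\leq C\,\PP(\cD(x,z)\cup\cD(z,y))$.
\end{proof}

\begin{proposition}[Superpolynomial case]\label{prop:super}
If $G$ is unimodular and quasi-transitive, $p_c<1$, and
$\log|B_r(o)|/\log r\to\infty$, then $\theta_G(p_c)=0$.
\end{proposition}

\begin{proof}
Fix $\vartheta>0$ and write $n=2s$. We first show that, for large $s$,
uniformly in $p\in[p_c/2,p_c)$,
\begin{equation}\label{eq:step}
 \min_z\PP_p(|K_z|\geq n)\geq\vartheta
 \quad\Longrightarrow\quad
 \max_x\PP_p(n\leq|K_x|<n^2)\leq s^{-\alpha/2}.
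\end{equation}
Let $|K|<n^2$ and $\overline K=K\cup\partial K$. In any configuration, at
most $(1+\Delta n)|\overline K|\leq Cn^3$ vertices have a cluster of size
at least $n$ in $G$ but not in $G\setminus\overline K$. Choose $R=n^{o(1)}$
with $|B_R(x)|\geq n^4$. Conditioning on $K_x$ and averaging over $B_R(x)$
gives a vertex $y\in B_R(x)$ with
\[
 \PP(\cD(x,y))\geq\tfrac18\vartheta\,\PP_p(n\leq|K_x|<n^2).
\]
Suppose that the conclusion of \eqref{eq:step} fails at $x$. Apply
Proposition~\ref{prop:bisect} at a midpoint of a geodesic from $x$ to $y$,
keep the likelier pair, and repeat. Over $\lceil\log_2R\rceil$ steps the
probability falls by a factor of at most $s^{o(1)}$, so it stays above
$s^{-\alpha}$ and every step is allowed. We reach a pair at distance at
most one that lies in two distinct open clusters with positive probability.
This is impossible, which proves \eqref{eq:step}.

If $\theta_G(p_c)>0$, put $3\vartheta=\min_z\PP_{p_c}(|K_z|=\infty)>0$. Fix
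a large even $n_0$, and choose $p<p_c$ with
$\min_z\PP_p(|K_z|\geq n_0)\geq2\vartheta$. Apply \eqref{eq:step}
inductively along $n_{i+1}=n_i^2$. The total loss is less than $\vartheta$
if $n_0$ is large. Hence there is percolation at $p$, a contradiction.
\end{proof}

\section{Nonunimodular site percolation}\label{sec:nonuni}

For transitive graphs the next result follows from \cite{Tim,Hut16}; see
\cite[Section~5]{TN}. We use the height method of \cite{Tim,HutNU}, which
\eqref{eq:kn} shortens considerably.

\begin{proposition}[Nonunimodular case]\label{prop:nonuni}
If $G$ is quasi-transitive and nonunimodular and $p_c<1$, then
$\theta_G(p_c)=0$.
\end{proposition}

\begin{proof}
Call $\log\mu(x)$ the height of $x$. Height differences are invariant under
automorphisms, bounded along edges, and unbounded in both directions. Let
$b_p(x,t)$ be the probability that $K_x$ contains a vertex at least $t$
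higher than $x$, and put $b_p(t)=\min_xb_p(x,t)$. By \eqref{eq:kn},
$b_p(t+t')\geq b_p(t)b_p(t')$ for $t,t'>0$.

For $p<p_c$, (Q1) and \eqref{eq:mtp} give
$\sum_y\PP_p(x\lr y)\mu(y)/\mu(x)<\infty$, so $b_p(t)\leq C_pe^{-t}$.
Supermultiplicativity improves this to $b_p(t)\leq e^{-t}$. Let
$p\uparrow p_c$, and compare the orbits by opening a path of bounded
length. We obtain
\begin{equation}\label{eq:height}
 b_{p_c}(x,t)\leq Ce^{-t}\qquad(x\in V,\ t\geq0).
\end{equation}
We work at $p_c$ from now on.

Almost surely, each cluster has finitely many vertices above any given
height $a$. To see this, fix $a'>a$. Choose $r$ such that each vertex above
height $a$ is within distance $r$ of a vertex above height $a'$. Let $U_n$
be the union of the $r$-balls that are centered above height $a'$ and miss
$B_n(x)$. If $K_x$ has infinitely many vertices above height $a$, then the
cluster of $x$ in $G\setminus U_n$ is adjacent to $U_n$ for every $n$.
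Given the states outside $U_n$, this adjacency implies that $K_x$ exceeds
height $a'$ with probability at least $p_c^{\Delta^{r+1}}$. By L\'evy's
zero--one law it does so almost surely. Since $a'$ is arbitrary,
\eqref{eq:height} proves the claim.

Each infinite cluster therefore has a finite, positive number $M$ of
highest vertices. Let $n_j$ count its vertices at depth in $[j,j+1)$ below
them. Let each of these $n_j$ vertices send mass $1/M$ to each highest
vertex. By \eqref{eq:mtp} and \eqref{eq:height},
\begin{equation}\label{eq:layers}
 \sum_i\EE\bigl[n_j/M;\ o_i\text{ is highest in an infinite cluster}\bigr]
 \leq C\qquad(j\geq0).
\end{equation}

Now consider the cluster of $o_i$ among the sites at most $j$ below $o_i$,
and let $L_j$ count the lower sites adjacent to it. Given the states in
this half-space, those $L_j$ sites are all closed with probability
$(1-p_c)^{L_j}$. In that case $K_{o_i}$ is finite by the claim. L\'evy's
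law shows that $L_j\to\infty$ almost surely when $K_{o_i}$ is infinite. On
the event in \eqref{eq:layers}, each of these sites is adjacent to a
cluster vertex at depth $j+O(1)$. Hence $T^{-1}\sum_{j<T}n_j\to\infty$ on
that event. By Fatou's lemma and \eqref{eq:layers}, the event has
probability zero for every $i$.
\end{proof}

\section{Polynomial growth}\label{sec:poly}

This section carries out for sites the scheme of \cite{OAI2}, which builds
on \cite{GM,MT,KN}.

\begin{proposition}[Polynomial case]\label{prop:poly}
If $G$ is quasi-transitive, $|B_r(o)|=O(r^d)$, and $p_c<1$, then
$\theta_G(p_c)=0$.
\end{proposition}

We use induction on the integer $d$. For $d\leq1$ the statement is vacuous,
since $p_c=1$. Assume for a contradiction that $\theta_G(p_c)>0$. Then $G$
is unimodular by Proposition~\ref{prop:nonuni}, and the infinite cluster at
$p_c$ is unique by Lemma~\ref{lem:twoarm}.

The quotient group in (Q3) is not virtually cyclic, because $p_c<1$. It
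therefore has a finite-index subgroup that surjects onto $\Z^2$. Pulling
back gives a finite-index subgroup $\Gamma\leq\Aut(G)$ and a surjective
homomorphism $\chi:\Gamma\to\Z^2$ that vanishes on vertex stabilizers.
Choose representatives $o=o_1,o_2,\dots$ of the finitely many
$\Gamma$-orbits, and set $\pi(\gamma o_i)=\chi(\gamma)$. Then
$\pi(\gamma v)=\pi(v)+\chi(\gamma)$, and $\pi$ has bounded increments along
edges. In connection events, a subset of $\R^2$ stands for its preimage
under $\pi$. Distances in $\R^2$ are measured in the supremum norm.

The group $\chi^{-1}(\{0\}\times\Z)$ acts on the slab
$\pi^{-1}([-R,R]\times\R)$ with finitely many orbits. So the infinite
components of the slab are quasi-transitive. Their growth is $O(r^{d-1})$,
because $r$ disjoint translates of one of their $r$-balls fit in a ball of
$G$ of radius $O(r)$. Their critical probabilities are at least $p_c(G)$.
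By induction, \emph{no slab contains an infinite cluster at $p_c(G)$}.

\subsection{Two moves}

Put $\eta=1/100$.

\begin{lemma}[Two moves]\label{lem:moves}
There is an absolute constant $A$ with the following property. For every
$\delta>0$ there is $\ell$ such that, for every $\kappa>0$, one can compose
$\pi$ with an invertible linear map and choose $p\in[p_c/2,p_c)$ so that:
\begin{itemize}
\item[(i)] adjacent vertices have images at distance at most $\kappa$;
\item[(ii)] for each $w\in V$ and each sign, given that $B_\ell(w)$ is
open, $w$ is joined to $\pi(w)+(1,\pm1)+[-\eta,\eta]^2$ inside
$\pi(w)+[-A,A]^2$ with $\PP_p$-probability greater than $1-\delta$.
\end{itemize}
\end{lemma}

\begin{proof}
We first work at $p_c$. Let $\delta_1<1/4$ be small, and let $\sigma$ be a
ball about $o$ that meets the infinite cluster with probability at least
$1-\delta_1^2$. Declare $\sigma$ open. Let $C_R\subset\R^2$ be the image of
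its cluster in the slab of half-width $R$, which is almost surely finite.
Call $(t,b)$ \emph{confining} if
\[
 \PP\bigl(C_R\subset\{(x,y):|y-tx|\leq b\}\bigr)\geq\delta_1,
\]
and let $b(R)<\infty$ be the infimum of $b$ over confining pairs.

Fix $M$, and apply uniqueness to $\sigma$ and two of its translates. For
large $R$, with probability at least $1-4\delta_1^2>1-\delta_1$, the set
$C_R$ contains points within $O_\sigma(1)$ of both $(M,0)$ and $(0,M)$.
Since $M$ is arbitrary, $b\to\infty$ and $|t|/b\to0$ as $R\to\infty$,
uniformly over confining pairs. Choose a confining pair with $b<2b(R)$ and
use the coordinates $(x/R,(y-tx)/b)$. Edge increments are now at most some
$\kappa'$ that tends to zero as $R\to\infty$. In these coordinates,
\begin{equation}\label{eq:confine}
 \PP(C_R\subset\{|y|\leq1\})\geq\delta_1,\qquad
 \PP(C_R\subset\{|y-t'x|\leq\tfrac12\})<\delta_1\quad\text{for all }t'.
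\end{equation}

Let $W=[-1,1]\times[-2,2]$. Consider the event that $\sigma$ is not joined
in $W$ to $\{|x|\geq1-\kappa',\,|y|\leq1\}$. This event and the first event
in \eqref{eq:confine} are decreasing, and together they force $K[\sigma]$
to be finite. By Harris's inequality the former has probability at most
$\delta_1$. Fix a small absolute constant $\eta_1$. The square-root trick
gives a point $u$ with $|u_1|=1$ and $|u_2|\leq1$ whose
$\eta_1$-neighborhood is reached from $\sigma$ in $W$ with probability at
least $1-\delta_1^{\,c}$. Here $c>0$ depends only on $\eta_1$.

Apply the second part of \eqref{eq:confine} with $t'=u_2/u_1$. A path in
the slab stays in $W$ up to and including its first exit from that strip.
The square-root trick gives $v\in W$ with $|v_2-t'v_1|\geq1/2$ and the same
connection property as $u$. Since $|\det(u,v)|\geq1/2$, the linear map
sending $u,v$ to $(1,1),(1,-1)$ has norm bounded by an absolute constant.
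Apply this map, having chosen $\eta_1$ small enough and
$\delta_1^{\,c}<\delta$.

Choose $\ell$, independently of $R$, so that every $\ell$-ball contains a
$\Gamma$-translate of $\sigma$. For large $R$ we obtain (i), and (ii) at
$p_c$. Up to translation, (ii) concerns finitely many events, each
witnessed by a finite open path. So it also holds slightly below $p_c$.
\end{proof}

\subsection{Passing to the next target}

The next lemma is a site version of \cite[Lemma~10]{KN}.

\begin{lemma}[Targets]\label{lem:target}
For every $\delta'>0$, the following holds for all sufficiently small
$\delta$, every $\ell$, and all $\kappa\leq\kappa_0(G,\delta,\ell)$. Assume
(i) and $p\in[p_c/2,p_c]$. Let $S\subset\R^2$ have $\eta$-neighborhood
$S^+$, let $T\subset V$, and suppose that $o\notin\pi^{-1}(S^+)\cup T$.
Consider independent site percolation with parameter $p$ on $S^+$ and
arbitrary parameters elsewhere. If
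\[
 \PP(w\lr T\mid B_\ell(w)\text{ open})\geq1-\delta
 \quad\text{whenever }\pi(B_\ell(w))\subset S^+,
\]
then $\PP(o\lr S,\ o\nlr T)\leq\delta'$.
\end{lemma}

\begin{proof}
For $1\leq j\leq J=\lfloor\eta/(2\kappa)\rfloor$, let $W_j$ be the union of
the balls $B_\ell(w)$ with $\operatorname{dist}(\pi(w),S)\leq j\kappa$.
These sets lie over $S^+$ if $\kappa$ is small, and
$W_j\cup\partial W_j\subset W_{j+1}$. Let $N_j$ be the set of sites of
$W_j$ adjacent to the cluster of $o$ in $G\setminus W_j$. It is nonempty
when $o\lr S$. The events that $N_j$ is nonempty and entirely closed are
disjoint. Hence, for every $N$,
\[
 \sum_{j\leq J}\PP(1\leq|N_j|\leq N)\leq(1-p)^{-N}.
\]
Choose $N$ large in terms of $G,\delta,\ell$, and then $\kappa$ so small
that some summand is at most $\delta$. Fix this $j$.

Let $\mathcal F$ be generated by the states in $W_j$, and put
\[
 \mathcal A=\{a\in W_j:\PP(a\lr T\mid\mathcal F)\geq1-\sqrt\delta\}.
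\]
Condition on a configuration outside $W_j$ with $|N_j|>N$. Among the balls
forming $W_j$, choose disjoint ones $B_\ell(w_i)$ that meet $N_j$ and
satisfy $\lambda\leq\sum_ip^{|B_\ell(w_i)|}\leq\lambda+1$, where
$\lambda=\log(1/\delta)$. With probability at least $1-\delta$, one of them
is open, and its center is then joined to $o$. The conditioning is
independent of $\mathcal F$, and Markov's inequality gives
$\PP(w_i\notin\mathcal A\mid B_\ell(w_i)\text{ open})\leq\sqrt\delta$. Thus
\[
 \PP(o\lr S,\ o\nlr\mathcal A)\leq2\delta+(\lambda+1)\sqrt\delta.
\]
Finally, \eqref{eq:kn} applied conditionally on $\mathcal F$ gives
$\PP(o\lr\mathcal A,\ o\nlr T)\leq\sqrt\delta$.
\end{proof}

\subsection{Renormalization}

\begin{proof}[Proof of Proposition~\ref{prop:poly}]
Consider the oriented lattice generated from $v_0=(1/2,0)$ by the steps
$(L,\pm L/2)$. The \emph{corridor} of an edge is its $(A+5)$-neighborhood.
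For a lattice vertex $v$, put
\[
 F_v=v+[0,2]\times[-3,3],\qquad Q_v=v+[-\varrho,\varrho]^2.
\]
Choose $\varrho\geq A+5$ so that corridors with a common endpoint $v$ meet
only in $Q_v$. Then choose $L\geq100$ so large that distinct boxes are
disjoint, each corridor meets only the boxes of its endpoints, and
corridors without a common endpoint are disjoint. Let $R_v$ be the union of
$Q_v$ and the two outgoing corridors, with the boxes of the two children
removed. The regions $R_v$ are pairwise disjoint.

Fix $\varepsilon>0$ such that oriented site percolation with parameter
$1-2\varepsilon$ survives with positive probability. Put
$\delta'=\varepsilon^2/(4L+2)$. Choose $\delta\leq\varepsilon$, $\ell$,
$\kappa$ and $p<p_c$, in this order, from Lemmas~\ref{lem:moves}
and~\ref{lem:target}. Work at $p$, conditionally on $B_\ell(o)$ being open.

\textbf{The corridor estimate.} Let $v'$ be a child of $v$. Fix the states
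of any set of sites outside their corridor. We claim that
\begin{equation}\label{eq:corridor}
 \PP(o\lr F_v,\ o\nlr F_{v'})\leq(2L+1)\delta'=\varepsilon^2/2.
\end{equation}
Use coordinates centered at $v$, let $t=\pm1/2$ be the slope of the edge,
and put
\[
 S_j=\bigl\{(x,y):\ j/2\leq x\leq\min\{L,2+2j\},\
 |y-tx|\leq\max\{2,4-j/4\}\bigr\}.
\]
Then $F_v\subset S_0$ and $S_{2L+1}=\varnothing$. Starting within $\eta$ of
a point $(x,y)\in S_j$, take the move whose sign is opposite to that of
$y-tx$. Its endpoint has first coordinate within $2\eta$ of $x+1$. Its
vertical distance from the line is at most
$\max\{|y-tx|-1/2,\,3/2\}+3\eta$. So the endpoint lies in
$S_{j+1}\cup F_{v'}$.

These moves stay in the corridor. The ball $B_\ell(o)$ lies outside every
$S_j^+$, and its being open can only help them. Apply
Lemma~\ref{lem:target} with $S=S_j$ and $T=S_{j+1}\cup F_{v'}$, and sum
over $j$. This proves \eqref{eq:corridor}.

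\textbf{The exploration.} Process the lattice level by level. Examine
$v_0$, and examine any later vertex that has a good parent, selecting one
such parent $v^-$. Examining $v$ means revealing the sites of $R_v$. Put
$\Lambda_v=R_v\cup\Lambda_{v^-}$, with $\Lambda_{v_0^-}=\varnothing$. Call
$v$ \emph{good} if, for both children $v'$,
\[
 \PP(o\lr F_{v'}\text{ in }\Lambda_v\cup Q_{v'}
 \mid\text{states in }\Lambda_v)\geq1-\varepsilon.
\]
Just before $v$ is examined, $R_v$ and the boxes of its children are
unrevealed. The event
$\mathcal E_v=\{o\lr F_v\text{ in }\Lambda_{v^-}\cup Q_v\}$ then has
conditional probability at least $1-\varepsilon$. This holds because $v^-$
is good, or by Lemma~\ref{lem:moves} if $v=v_0$.

For each child $v'$, apply \eqref{eq:corridor} with the revealed states
fixed and all sites outside $\Lambda_v\cup Q_{v'}$ declared closed. The
event $\mathcal E_v$ is determined by the states in $\Lambda_v$. By
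Markov's inequality, the conditional probability that $\mathcal E_v$ holds
and $v$ is not good is at most $\varepsilon$. So each examined vertex is
good with conditional probability at least $1-2\varepsilon$.

The good vertices therefore dominate the cluster of $v_0$ in oriented site
percolation with that parameter. With positive probability there are
infinitely many of them. If $v$ is good, then $K_o$ is adjacent to the
boxes of its children. Hence $\theta_G(p)>0$, contrary to $p<p_c$.
\end{proof}

\section{The multiscale induction}\label{sec:multi}

In this section $G$ need not have any symmetry. We assume only that its
degrees are at most $\Delta$ and that, for some $c_0>0$ and $0<a\leq1$,
\begin{equation}\label{eq:iso}
 |\partial S|\geq c_0|S|^a\qquad\text{for every finite }S\subset V.
\end{equation}
Constants may depend on $\Delta$, $c_0$ and $a$. Define
\[
 \beta_p(b,n)=\sup\bigl\{\PP_p(|K[S]|<n):
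 S\text{ finite and connected},\ |S|\geq b\bigr\}.
\]

\begin{lemma}[Growth step]\label{lem:growth}
There is $C_0$ with the following property. Let $p\in[1/\Delta,1)$ and
$\gamma\in(0,1]$, and put $p'=1-(1-p)^{1+(\Delta+1)\gamma}$. If $b\geq1$ is
an integer and
\[
 \beta_p(b,n)^\gamma\leq10^{-4},\qquad
 m^{a/2}\geq C_0(\Delta/\gamma)^{4b},
\]
then every finite connected $S$ satisfies
\[
 \PP_{p'}(|K[S]|<m^{a/2}n)\leq\PP_p(|K[S]|<m)+e^{-m^{a/2}/20}.
\]
\end{lemma}

\begin{proof}
Put $\varepsilon=1-(1-p)^\gamma\geq\gamma/\Delta$. Let $\omega$ be
$p$-percolation. Take independent Bernoulli variables of parameter
$\varepsilon$: one variable $\zeta_v$ for each site, and one variable
$\xi_{uv}$ for each ordered pair of neighbors. Call $v$ \emph{finally open}
if $\omega_v=1$, or $\zeta_v=1$, or $\xi_{uv}=1$ for some $u$. The finally
open sites are dominated by $p'$-percolation.

Reveal the cluster $K[S]$ in $\omega$. We may assume that it is finite and
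has at least $m$ vertices. We maintain a list $X_0,\dots,X_j$ of finite
connected sets whose sites are finally open or belong to $S$. Initially
$j=0$ and $X_0=K[S]$. Write $X=\bigcup_iX_i$ and
$U=V\setminus(X\cup\partial X)$. At the start of each round, the variables
$\omega_u$ and $\xi_{uv}$ with $u\in U$ will be unrevealed. We run
$T=\lceil2m^{a/2}\rceil$ rounds.

\textbf{Two increasing events.} Let $\sigma$ be finite and connected. Let
$Z=Z(\sigma)$ be the set reached from $\sigma$ by paths of length at most
$n$ whose sites outside $\sigma$ are $\omega$-open and lie in $U$. Say that
$\sigma$ \emph{joins} $X_i$ if $\sigma$ meets $X_i\cup\partial X_i$, or if
$\xi_{uv}=1$ for some $u\in Z\cap U$ and $v\in\partial X_i$. Define
\[
 \mathcal A(\sigma)=\{\sigma\text{ joins }X_0\},\qquad
 \mathcal C(\sigma)=\{\sigma\text{ joins some }X_i,\ i\geq1\}
 \cup\{|Z\cap U|\geq n\}.
\]
Both events increase with $\sigma$ and with the unrevealed variables.

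Suppose that $|\sigma|=b$. If $\sigma\not\subset U$, one of the two events
is certain. Otherwise let $t$ count the sites of $\partial X$ adjacent to
$Z$. In ordinary percolation, $K[\sigma]=Z$ whenever $|Z|<n$ and these $t$
sites are closed. By Jensen's inequality, both events fail with probability
at most
\[
 \EE[(1-p)^{\gamma t};|Z|<n]\leq
 \EE[(1-p)^t;|Z|<n]^\gamma\leq\beta_p(b,n)^\gamma\leq10^{-4}.
\]
By Harris's inequality, one of them has probability at least $0.99$.

\textbf{Midway seeds.} For each $z$, fix a connected set $\sigma_z\ni z$ of
size $b$. The event $\mathcal A(\sigma_z)$ is certain for $z\in X_0$. The
event $\mathcal C(\sigma_z)$ has probability at least $0.99$ when $z$ is
far from $X$. So every path from $X_0$ to a sufficiently distant vertex
contains consecutive vertices $z,z'$ such that both events have probability
at least $0.99$ for $\sigma_z\cup\sigma_{z'}$. Call this union a
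\emph{seed}.

There are at least $c_0m^a/\Delta$ disjoint such paths. Indeed, suppose
that a finite set $\Pi$ meets them all. Add to $\Pi$ the components of
$G\setminus\Pi$ that meet $X_0$. This gives a finite superset of $X_0$ with
at most $\Delta|\Pi|$ boundary sites, so \eqref{eq:iso} and Menger's
theorem apply. Each site lies in at most $\Delta^{b+1}$ of the resulting
seeds.

Put $J=\lceil3\varepsilon^{-2b}\rceil$. If $C_0$ is large, then
$2bJT\Delta^{b+1}\leq c_0m^a/\Delta$. In every round we can therefore
choose $J$ disjoint seeds on which $\zeta$ is unrevealed. Reveal $\zeta$ on
them. With probability at least $1-e^{-3}$, one seed $\sigma$ is entirely
$\zeta$-open. If none is, the round fails and the list is unchanged.

\textbf{Updating the list.} If $\sigma$ was found, explore $Z(\sigma)$ and
reveal $\xi_{uv}$ for $u\in Z\cap U$. The round succeeds if
$\mathcal A(\sigma)\cap\mathcal C(\sigma)$ occurs. In that case, enlarge
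$X_0$ by $Z$, the sets that $\sigma$ joins, and the linking sites $v$, and
remove the absorbed sets from the list. Otherwise append $Z$ to the list.
In both cases the variables attached to the new set $U$ are unrevealed.

Each round succeeds with conditional probability at least $0.9$. The
quantity $|X_0|/n-j$ rises by at least one on success, and falls by at most
one on failure. By Hoeffding's inequality, more than $T/4$ rounds fail with
probability at most $e^{-0.045T}\leq e^{-m^{a/2}/20}$. Outside this event,
$|X_0|\geq Tn/2\geq m^{a/2}n$ at the end.
\end{proof}

\begin{proposition}[Finite-size criterion]\label{prop:fsc}
For every $\tau>0$ there is $\delta>0$ such that, for every $b\geq1$, there
are $m_0,n_0$ with the following property. Let $p\in[1/\Delta,1)$ satisfy
$\beta_p(b,n_0)\leq\delta$, and put $p'=1-(1-p)^{1+\tau}$. Then, for every
$m\geq m_0$ and every finite connected $S$,
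\begin{equation}\label{eq:fsc}
 \PP_{p'}(|K[S]|<\infty)\leq\PP_p(|K[S]|<m)+Ce^{-m^{a/4}/20}.
\end{equation}
\end{proposition}

\begin{proof}
Choose $\gamma_0\in(0,1]$ with $(\Delta+1)\gamma_0<\tau$, and put
$\delta=10^{-4/\gamma_0}$. Choose $m_0$ with
$m_0^{a/2}\geq C_0(\Delta/\gamma_0)^{4b}$. For a large integer $n_0$, put
$n_1=n_0$ and, for $i\geq1$,
\[
 n_{i+1}=n_i^{1+a/2},\qquad
 b_i=\lceil\sqrt{\log n_i}\,\rceil,\qquad
 \gamma_i=(\log n_i)^{-a/16}.
\]
Define $p_0=p$ and $1-p_{i+1}=(1-p_i)^{1+(\Delta+1)\gamma_i}$. Since
$\sum_{i\geq1}\gamma_i\to0$ as $n_0\to\infty$, we may assume that
$p_i\leq p'$ for all $i$. We prove by induction that, for $i\geq1$,
$m\geq m_0$ and every $S$,
\begin{equation}\label{eq:induct}
 \PP_{p_i}(|K[S]|<n_i)\leq\PP_p(|K[S]|<m)+e^{-m^{a/2}/20}
 +\sum_{\substack{1\leq j<i\\ n_{j+1}>m}}e^{-n_j^{a/2}/20}.
\end{equation}
The last two terms total at most $Ce^{-m^{a/4}/20}$, because $n_{j+1}>m$
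implies $n_j>\sqrt m$.

The case $i=1$ is Lemma~\ref{lem:growth}. Assume \eqref{eq:induct} at $i$.
We have $b_i\geq m_0$ if $n_0$ is large. Taking $m=b_i$ and $|S|\geq b_i$
gives
\[
 \beta_{p_i}(b_i,n_i)^{\gamma_i}\leq
 C\exp\bigl[-(\log n_i)^{a/16}/20\bigr]\leq10^{-4}.
\]
Also $(\Delta/\gamma_i)^{4b_i}=n_i^{o(1)}$. For large $n_0$,
Lemma~\ref{lem:growth} therefore applies at $p_i$, with both of its size
parameters equal to $n_i$. This proves \eqref{eq:induct} at $i+1$ when
$n_{i+1}>m$. When $n_{i+1}\leq m$, it follows from monotonicity in the
parameter. Letting $i\to\infty$ proves \eqref{eq:fsc}.
\end{proof}

Take $\tau=b=1$ and use $\beta_p(1,n_0)\leq1-p^{n_0}$. The proposition then
shows that \eqref{eq:iso} implies $p_c(G)<1$. See \cite{HST} for another
route from isoperimetry to percolation.

\section{Proof of the main theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:critical}]
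By (Q3), Propositions~\ref{prop:super}, \ref{prop:nonuni}
and~\ref{prop:poly} cover all cases.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Section~\ref{sec:prelim}, $G$ is quasi-transitive, and $G$ and the $G_n$
satisfy \eqref{eq:iso} with $a=1/5$ and common constants. In particular
$p_c(G)<1$. Counting paths gives $p_c(G)\geq1/\Delta$.

\textbf{1. Large sets percolate in $G$.} For $p>p_c(G)$,
\begin{equation}\label{eq:large}
 \beta_p(b,\infty)\longrightarrow0\qquad(b\to\infty).
\end{equation}
Indeed, let $\vartheta=\min_z\PP_p(|K_z|=\infty)>0$. Every sufficiently
large set $S$ contains $M$ vertices at mutual distances greater than
$2r+2$. By independence in disjoint balls,
\[
 \PP_p(|K[S]|<\infty)\leq(1-\vartheta)^M
 +M\max_z\PP_p(z\lr\partial B_r(z),\ |K_z|<\infty).
\]
Choose $M$ large, and then $r$ large.

\textbf{2. Continuity of $\theta_G$.} The function is right-continuous,
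being nondecreasing and a decreasing limit of polynomials. It vanishes on
$[0,p_c(G)]$ by Theorem~\ref{thm:critical}. Left continuity above $p_c(G)$
goes back to \cite{Sch}; we include a proof for sites.

Let $p_c(G)<p_1<p$, and couple the parameters by uniform labels. Let $I$ be
the union of the infinite $p_1$-clusters. Let $\mathcal E$ be the event
that the $p$-cluster of $o$ is infinite and misses $I$. Let $K'$ be the
$p$-cluster of $o$ in $G\setminus(I\cup\partial I)$, and put
$N=|\partial K'\cap\partial I|$. Given the $p_1$-configuration and the
labels outside $\partial I$, the labels on $\partial I$ are independent and
uniform on $(p_1,1]$. Hence $N<\infty$ almost surely on $\mathcal E$.

Explore the $p$-cluster of $o$ until a set $S$ of $m$ open sites has been
found. Let $t$ count the sites of $\partial S$ adjacent to an infinite
$p_1$-cluster of $G\setminus(S\cup\partial S)$. The conditional mean of
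$(1-p_1)^t$ is at most $\beta_{p_1}(m,\infty)$, and $t\leq N$ on
$\mathcal E$. By \eqref{eq:large}, $\EE[(1-p_1)^N;\mathcal E]=0$, so
$\mathcal E$ is null. Thus, when the $p$-cluster of $o$ is infinite, $o$ is
almost surely joined to $I$ by a finite path with all labels strictly below
$p$. This proves left continuity at $p$.

\textbf{3. Convergence of $\theta_{G_n}$.} The event $\{|K_o|\geq m\}$ is
determined by a finite ball. Letting $n\to\infty$ and then $m\to\infty$
gives $\limsup_n\theta_{G_n}(p)\leq\theta_G(p)$ for every $p$.

Now let $p_c(G)<p<p'<1$, and define $\tau$ by $1-p'=(1-p)^{1+\tau}$. Take
$\delta$ from Proposition~\ref{prop:fsc}. By \eqref{eq:large} there is $b$
with $\beta_p(b,\infty)\leq\delta$ in $G$. Let $m_0,n_0$ be the
corresponding constants. The supremum defining $\beta_p(b,n_0)$ may be
restricted to sets of size exactly $b$, so it involves only balls of
bounded radius. By \eqref{eq:balls}, $\beta_p(b,n_0)\leq\delta$ in $G_n$
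for large $n$. Apply \eqref{eq:fsc} in $G_n$ with $S=\{o\}$, and multiply
by the probability that the root is open. For $m\geq m_0$ this gives
\[
 \theta_{G_n}(p')\geq\PP_p^{G_n}(|K_o|\geq m)-Ce^{-m^{1/20}/20}.
\]
Let $n\to\infty$, then $m\to\infty$, and then $p\uparrow p'$. By Step~2,
$\liminf_n\theta_{G_n}(p')\geq\theta_G(p')$. This inequality is trivial for
$p'=1$, and also for $p'\leq p_c(G)$, where $\theta_G$ vanishes. So
$\theta_{G_n}\to\theta_G$ pointwise. The functions are monotone and the
limit is continuous, so the convergence is uniform.

\textbf{4. Convergence of $p_c$.} If $p>p_c(G)$, Step~3 gives
$\theta_{G_n}(p)>0$ for large $n$. Hence
$\limsup_np_c(G_n)\leq p_c(G)$. Lemma~\ref{lem:lsc} gives the other
inequality.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:uniform}]
If the statement fails, there are $\varepsilon>0$ and graphs $G_n$ in the
class with $\PP_{p_c(G_n)}(|K_o|\geq n)\geq\varepsilon$. Since the degrees
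are bounded, a subsequence converges locally to some $G$. Along it,
$p_c(G_n)\to p_c(G)<1$ by Theorem~\ref{thm:main}. For fixed $m$, the
probability of $\{|K_o|\geq m\}$ is eventually the same polynomial in $G_n$
and in $G$. Thus $\PP_{p_c(G)}(|K_o|\geq m)\geq\varepsilon$ for every $m$,
contrary to Theorem~\ref{thm:critical}.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AKN} M. Aizenman, H. Kesten and C. M. Newman. Uniqueness of the
infinite cluster and continuity of connectivity functions for short and
long range percolation. \emph{Comm. Math. Phys.} 111 (1987), 505--531.

\bibitem{AV} T. Antunovi\'c and I. Veseli\'c. Sharpness of the phase
transition and exponential decay of the subcritical cluster size for
percolation on quasi-transitive graphs. \emph{J. Stat. Phys.} 130 (2008),
983--1009.

\bibitem{BLPS} I. Benjamini, R. Lyons, Y. Peres and O. Schramm.
Group-invariant percolation on graphs. \emph{Geom. Funct. Anal.} 9 (1999),
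29--66.

\bibitem{BS} I. Benjamini and O. Schramm. Percolation beyond $\Z^d$, many
questions and a few answers. \emph{Electron. Commun. Probab.} 1 (1996),
71--82.

\bibitem{BL} A. Bou-Rabee and J. Leder. Percolation after Anthropic: Lean~4
proofs of the Kozma--Nitzan connection inequalities and of site percolation
at criticality. Formalization repository, 2026.

\bibitem{DERST} S. Diskin, P. Easo, R. Ramanan Radhakrishnan, B. Sudakov
and V. Tassion. Supercritical sharpness of percolation. arXiv:2603.03257.

\bibitem{EH} P. Easo and T. Hutchcroft. The critical percolation
probability is local. arXiv:2310.10983.

\bibitem{Gou} J.-B. Gou\'er\'e. On the proof of the Kozma--Nitzan
conjecture. arXiv:2610.30063.

\bibitem{GM} G. R. Grimmett and J. M. Marstrand. The supercritical phase of
percolation is well behaved. \emph{Proc. Roy. Soc. London A} 430 (1990),
439--457.

\bibitem{Gro} M. Gromov. Groups of polynomial growth and expanding maps.
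\emph{Publ. Math. IH\'ES} 53 (1981), 53--78.

\bibitem{HST} I. Hartarsky, F. Severo and A. Teixeira. Weighted
isoperimetry implies percolation. arXiv:2609.07768.

\bibitem{Hut16} T. Hutchcroft. Critical percolation on any quasi-transitive
graph of exponential growth has no infinite clusters. \emph{C. R. Math.}
354 (2016), 944--947.

\bibitem{Hut20} T. Hutchcroft. Locality of the critical probability for
transitive graphs of exponential growth. \emph{Ann. Probab.} 48 (2020),
1352--1371.

\bibitem{HutNU} T. Hutchcroft. Nonuniqueness and mean-field criticality for
percolation on nonunimodular transitive graphs. \emph{J. Amer. Math. Soc.}
33 (2020), 1101--1165.

\bibitem{Jor} J. Jorritsma. Exploration-based proof of the Kozma--Nitzan
inequality. arXiv:2612.12949.

\bibitem{KN} G. Kozma and S. Nitzan. A reduction of the $\theta(p_c)=0$
problem to a conjectured inequality. arXiv:2401.12397.

\bibitem{Los} V. Losert. On the structure of groups with polynomial growth.
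\emph{Math. Z.} 195 (1987), 109--117.

\bibitem{LP} R. Lyons and Y. Peres. \emph{Probability on Trees and
Networks}. Cambridge University Press, 2016.

\bibitem{MT} S. Martineau and V. Tassion. Locality of percolation for
abelian Cayley graphs. \emph{Ann. Probab.} 45 (2017), 1247--1277.

\bibitem{OAI1} OpenAI. Critical bond and site percolation on the cubic
lattice. Preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem{OAI2} OpenAI. No percolation at criticality on quasi-transitive
graphs. Preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem{Sch} R. H. Schonmann. Stability of infinite clusters in
supercritical percolation. \emph{Probab. Theory Related Fields} 113 (1999),
287--300.

\bibitem{Tim} \'A. Tim\'ar. Percolation on nonunimodular transitive graphs.
\emph{Ann. Probab.} 34 (2006), 2344--2364.

\bibitem{TN} T. Tran and T. M. Nguyen. Locality of Bernoulli site
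percolation on transitive graphs. arXiv:2609.07026.

\bibitem{Tro85} V. I. Trofimov. Graphs with polynomial growth.
\emph{Math. USSR-Sb.} 51 (1985), 405--417.

\bibitem{Tro03} V. I. Trofimov. Undirected and directed graphs with near
polynomial growth. \emph{Discuss. Math. Graph Theory} 23 (2003), 383--391.

\end{thebibliography}

\end{document}
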